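# Exponential mixing of active scalars by the stochastic 2D Navier–Stokes equations at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the temperature in the randomly stirred 2D Boussinesq system without thermal diffusion mixes exponentially fast, almost surely. The viscosity is the ordinary one, the buoyancy and the data may be arbitrarily large, and four forced modes suffice. We prove the same for the density in the inhomogeneous Navier–Stokes equations, for discontinuous densities of any finite contrast, when sufficiently many low modes are forced. Each system has exactly one stationary law, and it attracts every solution.

## 1. Introduction

### 1.1 Setting

Let $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, with normalized measure. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_\sigma$ for the homogeneous $H^\sigma$ norm. Let $H$ be the space of mean-zero divergence-free $L^2$ fields, $P$ the orthogonal projection onto $H$, and $V=H\cap H^1$.

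The *physical parameters* are $\nu>0$, $g\in\mathbb R^2$, $a\in\mathbb R$, and an interval $[\theta_-,\theta_+]\ni0$ on which $1+a\theta>0$. Put
$$\Theta=\Big\{\theta\in L^\infty:\int\theta=0,\ \theta_-\le\theta\le\theta_+\Big\},\qquad \rho=1+a\theta .$$
Then $0<m\le\rho\le M$ for constants $m,M$. We give $\Theta$ the $H^{-1}$ metric, in which it is compact. On $\Theta$ we have $\|\theta\|_{-1}\le\|\theta\|_{-s}\le C\|\theta\|_{-1}^s$ for $0<s<1$.

Let $F=-F\subset\mathbb Z^2\setminus\{0\}$ be a finite set that generates $\mathbb Z^2$ and contains two vectors of different lengths. This is the Hairer–Mattingly condition. Put
$$H_k=\operatorname{span}\{k^\perp\cos(k\cdot x),\,k^\perp\sin(k\cdot x)\},\qquad H_F=\sum_{k\in F}H_k .$$
The noise is
$$W=\sum_{k\in F/\pm}c_k\,k^\perp\big(\beta_k\cos(k\cdot x)+\beta_k'\sin(k\cdot x)\big),$$
with $c_k>0$ and independent Brownian motions $\beta_k,\beta_k'$. We study the following system for $(\theta,u)\in\Theta\times H$:
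$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad P\big[\rho\,(du+u\cdot\nabla u\,dt-dW)-\theta g\,dt\big]=\nu\Delta u\,dt. \tag{1}$$

For $a=0$, this is the Boussinesq system with zero diffusivity. For $a=1$, it is the inhomogeneous Navier–Stokes system with density $\rho$, gravity $g$ (possibly zero) and force $\rho\,dW$. In the latter case the mean pressure gradient enforces zero net flux, $\int u=0$, as holds in a closed container.

### 1.2 Previous results

For *passive* scalars ($a=0$, $g=0$), almost sure exponential mixing is due to Bedrossian, Blumenthal and Punshon-Smith [3] for nondegenerate noise, and to Cooperman and Rowan [6] for the noise above. Bedrossian, Flynn and Punshon-Smith [4] strengthened it to an averaged estimate from $H^{-s}$ to $H^{-s}$. These proofs use the Markov process formed by the velocity and two particles. No such process exists when the scalar acts on the flow.

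For *active* scalars, the best result I know is that of Agresti, Cooperman and Flynn [2]. They prove exponential mixing for a Boussinesq system with **hyperviscosity** $\Delta^2$ and **sufficiently small coupling**. They note that "even replacing hyperviscosity with ordinary viscosity" poses a challenge.

Unique ergodicity for the Boussinesq system is known with positive diffusivity and noise in the temperature [7]. For variable density, Chen, Wang and Wang [5] constructed martingale solutions. I know of no earlier mixing or unique ergodicity theorem for that system.

### 1.3 Main result

**Theorem.** There is $N_0$, depending only on the physical parameters, with the following property. Assume either

- **(I)** $a=0$, or
- **(II)** $F\supset\{k:0<|k|\le N_0\}$.

Then (1) has a martingale solution for every initial state in $\Theta\times H$. There are constants $s,q\in(0,1)$ and $\gamma,C>0$ such that every martingale solution satisfies the following.

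**(a)** Almost surely, for all $t\ge0$,
$$\|\theta_t\|_{-1}\le\|\theta_t\|_{-s}\le Ke^{-\gamma t},\qquad\text{where }\ \mathbb E[K\mid\mathcal F_0]\le C(1+\|u_0\|^2).$$

**(b)** For deterministic data with $\|u_0\|_1\le R$,
$$\big(\mathbb E\|\theta_t\|_{-s}^q\big)^{1/q}\le C_R\,e^{-\gamma t}\|\theta_0\|_{-s}.$$

**(c)** The law of $(\theta_t,u_t)$ converges weakly on $\Theta\times H$ to $\delta_0\otimes\mu$, where $\mu$ is the invariant measure of the homogeneous stochastic Navier–Stokes equations. In particular, $\delta_0\otimes\mu$ is the only stationary law.

Case (I) removes both the hyperviscosity and the smallness assumption of [2]. In case (II), a discontinuous scalar multiplies the time derivative of the velocity. Since $\|\theta_t\|$ is conserved, (a) also gives exponential gradient growth: $\|\nabla\theta_t\|\ge K^{-1}e^{\gamma t}\|\theta_0\|^2$.

We do not treat vacuum, and we do not know whether four modes suffice when $a\neq0$. Uniqueness of solutions is never used.

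### 1.4 Method and quoted results

The starting point is the idea behind the compactness argument of [5]. The transported density needs to be controlled only in a negative Sobolev norm, because the momentum equation pairs it with the more regular velocity.

We make this quantitative. A scalar that is small in $H^{-s}$ behaves almost passively, however large its amplitude (Section 3). Mixing therefore weakens the coupling, and a well-mixed state keeps mixing forever with high probability (Section 4). A control argument shows that well-mixed states with moderate velocity can be reached from every state (Section 5). A renewal argument finishes the proof. The transfer of an $H^{-s}$ estimate between $C^1$-close flows is also the basis of [2].

The *passive system* is (1) with $a=0$ and $g=0$. Its solutions are unique, and we denote them by $(\bar\theta,\bar u)$. Besides textbook facts, we use the following results.

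**(F1)** ([4], main theorem, applied in §2.1.2 there to the setting of [6].) There are $s\in(0,1)$, $\sigma\ge3$ and $\gamma_0>0$ such that, for $\|u_0\|_\sigma\le R$, mean-zero $\theta_0$ and $n\in\mathbb N$,
$$\mathbb E\|\bar\theta_n\|_{-s}\le C_Re^{-\gamma_0n}\|\theta_0\|_{-s}.$$

**(F2)** (Parabolic smoothing; see [6, §2.2].) For each $\sigma$, the norms $\|\bar u(1)\|_\sigma$ are bounded in probability, uniformly for $u_0$ in bounded subsets of $V$.

**(F3)** ([10].) The law of $\bar u_t$ converges to $\mu$ in the bounded-Lipschitz metric, uniformly for $u_0$ in bounded subsets of $V$.

**(F4)** ([9, §4].) Start from $F$, and repeatedly adjoin $k+l$ for non-parallel $k,l$ already obtained with $|k|\ne|l|$. This produces all of $\mathbb Z^2\setminus\{0\}$.

## 2. Solutions

A *driving path* is a path $z\in C([0,T];H_F)$ with $z(0)=0$. Put $|z|=\sup_t\|z(t)\|_3$. Constants in deterministic estimates do not depend on $F$.

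A *solution driven by $z$* is a pair $\theta\in C([0,T];\Theta)$, $u\in L^\infty H\cap L^2V$ with two properties. First, the transport equation holds in distributions. Second, $v=u-z$ is a weak solution, with initial value $u_0$, of
$$P[\rho(\partial_ty+u\cdot\nabla y)]-\nu\Delta y=Pf \tag{2}$$
for $f=\theta g+\nu\Delta z-\rho u\cdot\nabla z$. Here $y\in L^\infty H\cap L^2V$ is a weak solution of (2) if
$$\iint\big(\rho y\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\nu\nabla y:\nabla\varphi+f\cdot\varphi\big)+\int\rho_0y_0\cdot\varphi(0)=0$$
for all smooth $H$-valued $\varphi$ with $\varphi(T)=0$.

A *martingale solution* consists of a filtered probability space satisfying the usual conditions, a Wiener process $W$ as above for that filtration, and an adapted process $X=(\theta,u)$ that is almost surely a solution driven by $W$ on every $[0,T]$.

Let $\mathbb X(t_0,T)=H^1(t_0,T;H)\cap L^2(t_0,T;H^2)$.

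**Lemma 1.** Let $(\theta,u)$ be a solution. For any $f\in L^2_{t,x}$ and $y_0\in H$, equation (2) has a unique weak solution. It lies in $C([0,T];H)$ and in $\mathbb X(t_0,T)$ for every $t_0>0$. If $y_0\in V$, it lies in $\mathbb X(0,T)$. Moreover,
$$\tfrac12\tfrac d{dt}\int\rho|y|^2+\nu\|y\|_1^2=\int f\cdot y, \tag{3}$$
$$T\|y(T)\|_1^2\le Ce^{C\int_0^T\|u\|_{L^4}^4}\int_0^T\big(\|y\|_1^2+t\|f\|^2\big)dt, \tag{4}$$
$$\sup_t\|y\|_1^2+\int_0^T\big(\|\partial_ty\|^2+\|y\|_2^2\big)\le Ce^{C\int_0^T\|u\|_{L^\infty}^2}\Big(\|y_0\|_1^2+\int_0^T\|f\|^2\Big). \tag{5}$$

*Proof.* Consider Fourier–Galerkin approximations of the linear equation (2). Testing with $y$ and using the continuity equation gives (3). Testing with $\partial_ty$, and using the equation to bound $\Delta y$, gives
$$\tfrac d{dt}\|y\|_1^2+c\big(\|\partial_ty\|^2+\|y\|_2^2\big)\le C\|f\|^2+C\|u\cdot\nabla y\|^2 .$$
The quantity $\|u\cdot\nabla y\|^2$ is at most $\varepsilon\|y\|_2^2+C_\varepsilon\|u\|_{L^4}^4\|y\|_1^2$, and also at most $\|u\|_{L^\infty}^2\|y\|_1^2$. By Ladyzhenskaya's inequality, $u\in L^4_{t,x}$. So for $y_0\in V$, Gronwall's lemma gives a solution in $\mathbb X(0,T)$ satisfying (4) and (5). It satisfies (3) by density of smooth functions in $\mathbb X$. Data in $H$ are handled by approximation, using (3) for differences and the weight $t$ in the inequality above.

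For uniqueness, let $y$ be a weak solution with $y_0=0$ and $f=0$. Since $\rho u\otimes y\in L^2_{t,x}$, test functions in $\mathbb X(0,T)$ are allowed. By time reversal and the existence part, there is $\varphi\in\mathbb X(0,T)$ with $\varphi(T)=0$ and $P[\rho(\partial_t\varphi+u\cdot\nabla\varphi)]+\nu\Delta\varphi=y$. Testing with $\varphi$ gives $y=0$. ∎

Lemma 1 applies to $v$. Hence $u$ is continuous in $H$, and continuous in $V$ for $t>0$. A solution can be restarted at any time $t_0$, with driving path $z(t_0+\cdot)-z(t_0)$.

**Existence.** We follow the scheme of [5]. Let $P_n$ project onto the modes $|k|\le n$ of $H$. Let $v^n$ solve the $P_n$-Galerkin equation for $v$, with $u^n=v^n+W$ and with $\theta^n$ transported by the flow $\Phi^n$ of $u^n$. The coefficients $\int\theta^n\varphi=\int\theta_0\,\varphi\circ\Phi^n$ are locally Lipschitz in the path $v^n$, so Picard iteration gives an adapted solution. By (3) it is global, and it is bounded in $L^\infty H\cap L^2V$ in terms of $\|u_0\|$, $T$ and $|W|$.

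Suppose $|W|\le R$. Then $\theta^n$ is uniformly Lipschitz in time with values in $H^{-1}$, and $P_n(\rho^nv^n)$ is bounded in $L^2H\cap H^1V'$. Along a subsequence, $\theta^n\to\theta$ in $C_tH^{-1}$, $v^n\rightharpoonup v$ in $L^2V$, and $P_n(\rho^nv^n)\to P(\rho v)$ in $L^2V'$. Therefore $\iint\rho^n|v^n|^2\to\iint\rho|v|^2$, and so $\iint\rho^n|v^n-v|^2\to0$.

The laws of $(\theta^n,v^n,W)$ are thus tight in $C_t\Theta\times L^2_tH\times C_tH_F$, locally in time. By Skorokhod's theorem we may pass to the limit almost surely in the weak formulation. Independence of future noise increments from the past survives in the limit. This gives a martingale solution.

**Lemma 2.** Let $\mathcal E=\int\rho|u|^2$. There are $C,c,R_{\mathcal E}>0$ such that, for every martingale solution and every finite stopping time $\tau$,
$$\mathbb E\Big[\mathcal E_{\tau+t}+\int_{\tau+t}^{\tau+t+1}\|u\|_1^2\,\Big|\,\mathcal F_\tau\Big]\le C(1+\mathcal E_\tau),\qquad \mathbb E[e^{c(\tau'-\tau)}\mid\mathcal F_\tau]\le1+\mathcal E_\tau,$$
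where $\tau'=\inf\{t\ge\tau:\mathcal E_t\le R_{\mathcal E}\}$.

*Proof.* Write $W=\sum_j\beta_je_j$. The processes $\int\rho|v|^2$, $\int\rho v\cdot e_j$ and $\int\rho e_i\cdot e_j$ are absolutely continuous. The finite-dimensional Itô formula gives
$$d\mathcal E=\Big(-2\nu\|u\|_1^2+2\int\theta g\cdot u+\sum_j\int\rho|e_j|^2\Big)dt+2\int\rho u\cdot dW .$$
The drift is at most $C-\nu\|u\|_1^2\le C-(\nu/M)\mathcal E$, which gives the first bound. For suitable $c$ and $R_{\mathcal E}$, the process $e^{c(t-\tau)}(1+\mathcal E_t)$ is a nonnegative local supermartingale on $[\tau,\tau']$. This gives the second. ∎

We need two facts about transport. If $\Psi$ is a measure-preserving bi-Lipschitz map and $0\le s\le1$, then
$$\|\theta\circ\Psi^{-1}\|_{-s}\le\operatorname{Lip}(\Psi)^s\|\theta\|_{-s}. \tag{6}$$
This follows by duality and interpolation between $L^2$ and $H^1$. Next, let $\theta$ and $\tilde\theta$ have the same initial value in $\Theta$ and be transported by divergence-free fields $u$ and $\tilde u$. Testing against a function transported by $\tilde u$ gives
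$$\|\theta_t-\tilde\theta_t\|_{-1}\le Ce^{\int_0^t\|\nabla\tilde u\|_{L^\infty}}\int_0^t\|u-\tilde u\|. \tag{7}$$

## 3. A well-mixed scalar is almost passive

This section is deterministic. Fix $T\ge1$. Constants may depend on $T$.

For a passive solution with $u_0\in V$ driven by $\bar z$, put $\bar v=\bar u-\bar z$ and
$$A=1+|\bar z|^2+\sup_{t\le T}\|\bar u\|_1^2+\int_0^T\|\bar u\|_2^2 .$$

**Lemma 3.** We have $\int_0^T\|\bar u\|_{5/2}\le CA$ and $\int_0^T\|\nabla\bar u\|_{L^\infty}\le CA^{3/4}$.

*Proof.* By Ladyzhenskaya's inequality,
$$\|P(\bar u\cdot\nabla\bar u)\|_1^2=\|\bar u\cdot\nabla\operatorname{curl}\bar u\|^2\le CA\|\bar u\|_2\|\bar u\|_3 .$$
Hence $\frac d{dt}\|\bar v\|_2^2+\nu\|\bar v\|_3^2\le CA+CA^2\|\bar u\|_2^2$. Multiplying by $t$ and integrating gives $\int_0^Tt\|\bar u\|_3^2\le CA^3$. For $0<\kappa<1$, Hölder's inequality then gives
$$\int_0^T\|\bar u\|_{2+\kappa}\le\int_0^Tt^{-\kappa/2}\|\bar u\|_2^{1-\kappa}\big(t^{1/2}\|\bar u\|_3\big)^\kappa\le CA^{1/2+\kappa}.$$
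Take $\kappa=1/2$ and $\kappa=1/4$. ∎

The next lemma yields a Lipschitz velocity although $\rho$ is only measurable. It is a perturbation argument in the manner of Meyers [11].

**Lemma 4.** There is $p\in(2,3]$ with the following property. If $y\in\mathbb X(0,t_*)$, $y(0)=0$ and $P(\rho\partial_ty)-\nu\Delta y=Pf$, then $\|\nabla^2y\|_{L^p_{t,x}}\le C\|f\|_{L^p_{t,x}}$, uniformly in $t_*\le T$.

*Proof.* Let $\mathcal Rf=M\partial_t\phi$, where $M\partial_t\phi-\nu\Delta\phi=Pf$ and $\phi(0)=0$. Testing with $\partial_t\phi$ shows that $\mathcal R$ has norm at most $1$ on $L^2_{t,x}$. By maximal regularity for the heat equation, it is bounded on $L^4_{t,x}$. By Riesz–Thorin, $(1-m/M)\|\mathcal R\|_{L^p\to L^p}<1$ for some $p\in(2,3]$.

The function $G=M\partial_ty$ satisfies $G=\mathcal R\big(f+(1-\rho/M)G\big)$. The right side is a contraction in $G$ on both $L^2$ and $L^p$, so the two fixed points coincide. Thus $\|\partial_ty\|_{L^p}\le C\|f\|_{L^p}$, and the equation bounds $\nabla^2y$. ∎

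**Proposition 5.** Fix $s\in(0,1)$. There is $C_*=C_*(T)$ with the following property. Let $(\theta,u)$ be any solution driven by $z$, with $u_0\in V$. Let $(\bar\theta,\bar u)$ be the passive solution with the same data, driven by $\bar z$. If
$$\delta:=\|\theta_0\|_{-s}+|z-\bar z|\le e^{-C_*A},$$
then:

1. $\sup_{t\le T}\|\theta_t\|_{-s}\le e^{C_*A}\|\theta_0\|_{-s}$;
2. $\sup_{t\le T}\|u-\bar u\|\le\delta^{1/16}$ and $\|u_T-\bar u_T\|_1\le1$;
3. $\|\theta_T\|_{-s}\le2\|\bar\theta_T\|_{-s}$.

*Proof.* We may assume $\delta>0$. The letter $Q$ denotes quantities bounded by $e^{CA}$, with $C$ independent of $C_*$. For fixed $\alpha>0$, we can make $Q\delta^\alpha$ as small as we like by enlarging $C_*$.

Put $\zeta=z-\bar z$ and $w=v-\bar v$, so that $u=\bar u+w+\zeta$. Let
$$J(t)=\int_0^t\big(\|w\|_{L^\infty}^2+\|\nabla w\|_{L^\infty}\big).$$
Since $v,\bar v\in\mathbb X(0,T)$, the derivation of (8) below, read without tracking constants, shows that $J(T)<\infty$. Let $t_*\le T$ be maximal with $J(t_*)\le1$. We work on $[0,t_*]$.

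*Step 1: strong norms.* By Lemma 3, $\int(\|u\|_{L^\infty}^2+\|\nabla u\|_{L^\infty})\le CA$. So (6) gives $\|\theta_t\|_{-s}\le Q\|\theta_0\|_{-s}$, and (5) bounds $v$ by $Q$ in $\mathbb X\cap L^\infty V$.

It follows that $u\in L^\infty_tL^{12}_x$ and $\nabla u\in L^4_{t,x}$ with norms at most $Q$. Hence $\|u\cdot\nabla u\|_{L^3_{t,x}}\le Q$. Apply Lemma 4 to $y=tv$, whose right side is
$$\rho v+t(\theta g+\nu\Delta z-\rho u\cdot\nabla u).$$
Doing the same for $t\bar v$, we obtain $\|t\nabla^2w\|_{L^p_{t,x}}\le Q$.

Define $r>2$ by $\frac1r=\frac38+\frac1{4p}$. Since $t^{-1/4}\in L^2(0,T)$,
$$\int\|\nabla^2w\|_{L^r}\le\int t^{-1/4}\|\nabla^2w\|^{3/4}\|t\nabla^2w\|_{L^p}^{1/4}\le Q. \tag{8}$$

*Step 2: weak smallness of $\theta$ makes $w$ small.* Let
$$D=\partial_t\bar v+\bar u\cdot\nabla\bar u=\nu\Delta\bar u+(I-P)\operatorname{div}(\bar u\otimes\bar u).$$
Then $\|D\|_{1/2}\le C(\|\bar u\|_{5/2}+\|\bar u\|_2^2)$, so $\int\|D\|_{1/2}\le CA$. Subtracting the two momentum equations gives
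$$P[\rho(\partial_tw+u\cdot\nabla w)]-\nu\Delta w=P\big[\theta(g-aD)+\nu\Delta\zeta-\rho u\cdot\nabla\zeta-\rho(w+\zeta)\cdot\nabla\bar u\big].$$
Multiplication maps $H^{1/2}\times H^1$ continuously into $H^{1/4}$. Also $\|\theta\|_{-1/4}\le C\|\theta\|_{-1}^{1/4}\le Q\delta^{1/4}$. Therefore
$$\Big|\int\theta(g-aD)\cdot w\Big|\le C\|\theta\|_{-1/4}(1+\|D\|_{1/2})\|w\|_1\le Q\delta^{1/4}(1+\|D\|_{1/2}).$$
In (3), the terms containing $\zeta$ contribute at most $Q\delta$ after integration in time. The remaining term is at most $C\|\nabla\bar u\|_{L^\infty}\|w\|^2$. Since $w(0)=0$, Gronwall's lemma gives
$$\sup_t\|w\|^2+\int\|w\|_1^2\le Q\delta^{1/4}. \tag{9}$$

*Step 3: closing the bootstrap.* We use
$$\|w\|_{L^\infty}^2\le C\|w\|\|w\|_2,\qquad \|\nabla w\|_{L^\infty}\le C\|w\|^\beta\|\nabla^2w\|_{L^r}^{1-\beta},\qquad \beta=\frac{r-2}{3r-2}.$$
With (8) and (9), these give $J(t_*)\le Q\delta^\alpha$ for $\alpha=\beta/8$. For large $C_*$ this is less than $1$, so $t_*=T$. This proves assertion 1 and the first half of assertion 2.

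For $0<h\le1/2$, averaging over starting times in $[T-h,T]$ gives
$$\|w(T)\|_1^2\le\frac1h\int_0^T\|w\|_1^2+2\int_{T-h}^T\|\partial_tw\|\|w\|_2\le Q\big(h^{-1}\delta^{1/4}+h^{1/2-1/p}\big).$$
Taking $h=\delta^{1/8}$ completes assertion 2.

*Step 4: the flows.* Let $\Phi$ and $\bar\Phi$ be the flows of $u$ and $\bar u$. Gronwall's lemma gives $\sup_t\|\Phi_t-\bar\Phi_t\|_{L^\infty}\le Q\delta^\alpha$. Since $\|\nabla\bar u\|_{C^{1/4}}\le C\|\bar u\|_{5/2}$, a second application gives
$$\|\nabla\Phi_T-\nabla\bar\Phi_T\|_{L^\infty}\le Q\int_0^T\Big(\|\nabla(u-\bar u)\|_{L^\infty}+\|\bar u\|_{5/2}\|\Phi_t-\bar\Phi_t\|_{L^\infty}^{1/4}\Big)\le Q\delta^{\alpha/4}.$$
So for large $C_*$ the map $\Psi=\Phi_T\circ\bar\Phi_T^{-1}$ has $\operatorname{Lip}(\Psi)\le2$. Since $\theta_T=\bar\theta_T\circ\Psi^{-1}$, assertion 3 follows from (6). ∎

The error in assertion 3 is multiplicative. This is why a small power of $\delta$ in (9) is enough.

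## 4. Well-mixed states keep mixing

Take $s$ from (F1). Consider the passive system driven by $W$, and put $Y=\|u_0\|_1^2$. The enstrophy identity is
$$d\|\bar u\|_1^2=(b_0-2\nu\|\bar u\|_2^2)\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\|\bar u\|_1^2\,dt,$$
with a constant $b_0$ and a martingale $\mathcal M$. It gives
$$\mathbb E\|\bar u_t\|_1^2\le e^{-\nu t}Y+C_0. \tag{10}$$
Define
$$Z=1+|W|^2+\frac{b_0e^{\nu T}}\nu+\sup_{t\le T}\int_0^te^{\nu t'}\Big(d\mathcal M-\frac\nu2\|\bar u\|_2^2\,dt'\Big).$$
Apply the enstrophy identity to $e^{\nu t}\|\bar u\|_1^2$ and use the exponential martingale inequality. We get, with $\eta_T>0$ independent of $u_0$,
$$A\le C_T(Y+Z),\qquad\|\bar u_T\|_1^2\le e^{-\nu T}(Y+Z),\qquad\mathbb Ee^{\eta_TZ}\le2. \tag{11}$$
Lemma 3 on unit intervals, together with (10) and (11), gives
$$\mathbb E\int_0^n\|\nabla\bar u\|_{L^\infty}\le C_1(Y+n)\qquad\text{for all }n\in\mathbb N. \tag{12}$$

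**Lemma 6.** There are $\lambda,q_0>0$ and an integer $T$ with $e^{-\nu T}\le1/8$ such that the following holds. For all $u_0\in V$ and $\theta_0\ne0$, the random variable
$$\Xi=\log\frac{2\|\bar\theta_T\|_{-s}}{\|\theta_0\|_{-s}}+\lambda\big(2+2\|\bar u_T\|_1^2-Y\big)$$
satisfies $\mathbb Ee^{q\Xi}\le e^{-q/2}$ for $0<q\le q_0$.

*Proof.* Let $\ell_t=\log(\|\bar\theta_t\|_{-s}/\|\theta_0\|_{-s})$. By (6), $|\ell_T-\ell_t|\le\int_t^T\|\nabla\bar u\|_{L^\infty}$. We claim that, with $C_2=2C_1+\gamma_0$ and for all large integers $T$,
$$\mathbb E\ell_T\le C_2Y-\gamma_0T/2. \tag{13}$$

For $Y\ge T$ this follows from (12). For $Y\le T$, fix a small $\varepsilon>0$ and let $t=\lceil\varepsilon T\rceil$. By (10) and (F2), there is $R=R(\varepsilon)$ such that $\mathbb P(\|\bar u_t\|_\sigma>R)\le\varepsilon$ for all large $T$. After time $t$, use (F1) and Jensen's inequality on $\{\|\bar u_t\|_\sigma\le R\}$, and use (12) on the complement. Taking $C_R\ge1$, we get
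$$\mathbb E\ell_T\le C_1(Y+t)+\log C_R-\gamma_0(1-\varepsilon)(T-t)+C_1(C_0+1+\varepsilon T).$$
Choosing first $\varepsilon$ small and then $T$ large proves (13).

Set $\lambda=\max(4,2C_2)$. By (10) and (13), we can fix $T$ so that $\mathbb E\Xi\le-1$ for all data. By Lemma 3 and (11), $|\ell_T|\le C(Y+Z)^{3/4}\le Y+CZ$. Hence
$$\Xi\le CZ-Y,\qquad|\Xi|\le C(Y+Z).$$
For small $q$, the first bound gives $\mathbb Ee^{q\Xi}\le2^{qC/\eta_T}e^{-qY}$. This is at most $e^{-q}$ once $Y$ exceeds a constant $R_1$. For $Y\le R_1$, the second bound and Taylor's formula give $\mathbb Ee^{q\Xi}\le1-q+Cq^2$. ∎

Fix this $T$ and the corresponding $C_*$. Given a martingale solution and a finite stopping time $\tau$ with $u_\tau\in V$, put
$$t_n=\tau+nT,\qquad\delta_n=\|\theta_{t_n}\|_{-s},\qquad Y_n=\|u_{t_n}\|_1^2 .$$
On $[t_n,t_{n+1}]$, run the passive system from $X_{t_n}$ with the same noise increments. Let $A_n$ and $Z_n$ be its variables $A$ and $Z$. Define the first failed block
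$$\mathfrak n=\inf\{n\ge0:\delta_ne^{C_*A_n}>e^{-n/4}\}.$$
Then $\{\mathfrak n\ge n\}\in\mathcal F_{t_n}$. Proposition 5 applies on every block $n<\mathfrak n$, and on such a block
$$\sup_{t\in[t_n,t_{n+1}]}\|\theta_t\|_{-s}\le\delta_ne^{C_*A_n}\le e^{-n/4}. \tag{14}$$

**Proposition 7.** There is $q_1\in(0,1)$ such that, for $0<q\le q_1$ and on the event $\{\|u_\tau\|_1\le R\}$,
$$\mathbb E\big[(\delta_ne^{C_*A_n})^q;\ \mathfrak n\ge n\mid\mathcal F_\tau\big]\le C_R\,\delta_0^q\,e^{-qn/2}, \tag{15}$$
$$\mathbb P(\mathfrak n=n\mid\mathcal F_\tau)\le C_R\,\delta_0^q\,e^{-qn/4}. \tag{16}$$

*Proof.* The case $\theta_\tau=0$ is trivial. Otherwise, on $\{\mathfrak n>n\}$, Proposition 5 gives
$$\delta_{n+1}e^{\lambda Y_{n+1}}\le e^{\Xi_n}\,\delta_ne^{\lambda Y_n},$$
where $\Xi_n$ is the variable of Lemma 6 for block $n$. The noise increments after $t_n$ are independent of $\mathcal F_{t_n}$. So Lemma 6 and induction give
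$$\mathbb E[\delta_n^{2q};\ \mathfrak n\ge n\mid\mathcal F_\tau]\le C_R\,\delta_0^{2q}e^{-qn}\qquad(2q\le q_0).$$

By Proposition 5 and (11), $Y_{n+1}\le Y_n/4+3Z_n$ on $\{\mathfrak n>n\}$. Hence on $\{\mathfrak n\ge n\}$,
$$A_n\le C\Big(R^2+\sum_{j\le n}4^{j-n}Z_j\Big).$$
By convexity and (11), $\mathbb E[e^{2qC_*A_n};\ \mathfrak n\ge n\mid\mathcal F_\tau]\le C_R$ for small $q$, uniformly in $n$. Cauchy–Schwarz now gives (15), and Markov's inequality gives (16). ∎

## 5. Reaching well-mixed states

For Borel sets $\mathcal S,\mathcal T\subset\Theta\times H$, write $\mathcal S\leadsto\mathcal T$ if there are $h,\pi_0>0$ such that
$$\mathbb P(X_{\tau+h}\in\mathcal T\mid\mathcal F_\tau)\ge\pi_0\quad\text{on }\{X_\tau\in\mathcal S\}$$
for every martingale solution and every finite stopping time $\tau$. This relation is transitive.

We verify it by the following *tube criterion*. Suppose we have finitely many tubes $\{z:|z-\tilde z_j|<r_j\}$ of driving paths on $[0,h]$. Suppose that for each state in $\mathcal S$ there is a tube such that every solution from that state, driven by a path in that tube, ends in $\mathcal T$. Then $\mathcal S\leadsto\mathcal T$. Indeed, conditionally on $\mathcal F_\tau$ the starting state is fixed and the noise increments have Wiener law, which gives each tube positive mass.

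Put
$$L(R)=\{\|u\|\le R\},\qquad B(\varepsilon,R)=\{\|\theta\|_{-1}\le\varepsilon,\ \|u\|_1\le R\}.$$

**Proposition 8.** In case (I), and in case (II) with a suitable $N_0$, there is $R_*$ such that $L(R)\leadsto B(\varepsilon,R_*)$ for all $R,\varepsilon>0$.

It is essential that $R_*$ does not depend on $\varepsilon$, since a large leftover velocity could undo the mixing.

*Proof.* We begin with a relative energy estimate. Let $y$ be a continuous, piecewise linear path of trigonometric polynomials in $H$. Put $\hat u=y+z$ and $e=u-\hat u$. Then $e$ solves (2) with
$$f=\theta g+\nu\Delta\hat u-\rho e\cdot\nabla\hat u-\rho(\partial_ty+\hat u\cdot\nabla\hat u).$$
By (3),
$$\sup_t\|e\|+\|e\|_{L^2V}\le Ce^{C\int\|\hat u\|_3}\Big(\|e(0)\|+\int\big(1+\|\hat u\|_2+\|P[\rho(\partial_ty+\hat u\cdot\nabla\hat u)]\|\big)\Big). \tag{17}$$
The constant depends only on the physical parameters.

*Step 1: slowing down.* If $|z|$ is small, the right side of (3) for $v$ is at most $C\|v\|+\frac\nu2\|v\|^2$. Hence $L(R)\leadsto L(R_0)$ for every $R$, where $R_0$ depends only on the physical parameters.

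*Step 2: fast shears.* We show that for each $\varepsilon>0$ there is $R'$ with $L(R_0)\leadsto B(\varepsilon,R')$.

Pick non-parallel $k,l\in F$. In case (II), take the coordinate vectors. Let $S_k^t$ be the flow of the shear $k^\perp\cos(k\cdot x)$. Apply the Riemann–Lebesgue lemma to each Fourier mode. It shows that as $t\to\infty$, $\theta\circ S_k^{-t}$ converges weakly to the projection of $\theta$ onto the modes parallel to $k$. Thus
$$\lim_{t_1\to\infty}\lim_{t_2\to\infty}\|\theta\circ S_k^{-t_1}\circ S_l^{-t_2}\|_{-1}=0 .$$
Since $\Theta$ is compact, finitely many pairs $(t_1,t_2)$ suffice to make this norm less than $\varepsilon/2$ for every $\theta\in\Theta$.

For each pair, let $U(t)$, $0\le t\le1$, be a smooth path that vanishes at both ends and performs the two shears one after the other. Then $U\cdot\nabla U=0$. For $h\le1$, let $\tilde z(t)=h^{-1}U(t/h)$ on $[0,h]$.

If $|z-\tilde z|<1$, then $\int_0^h(\|z\|_3+\|z\cdot\nabla z\|)\le C_U$, uniformly in $h$. So (17) with $y=0$ gives $\sup_t\|u-\tilde z\|\le C_U$. By (7),
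$$\|\theta_h-\theta_0\circ S_k^{-t_1}\circ S_l^{-t_2}\|_{-1}\le C_Uh .$$
Fix $h$ so that this is at most $\varepsilon/2$ for all the pairs. Then (4) bounds $\|u_h\|_1$ by some $R'$, and the tube criterion applies.

*Step 3: fast changes of velocity.* We use the saturation method of Agrachev and Sarychev [1], in the scaling form of [8]. Let $\Pi=P$ if $a=0$, and $\Pi=I$ otherwise. In both cases $\|P(\rho f)\|\le M\|\Pi f\|$.

Call a trigonometric polynomial $\xi\in H$ *admissible* if the following holds. For every trigonometric polynomial $u_*\in H$ and every $\eta>0$, there are $h\le\eta$, a piecewise linear driving path $\tilde z$, and a piecewise linear path $\tilde u$ of trigonometric polynomials in $H$ from $u_*$ to $u_*+\xi$, with
$$\int_0^h\Big(\|\tilde u\|_3+\big\|\Pi\big(\partial_t(\tilde u-\tilde z)+\tilde u\cdot\nabla\tilde u\big)\big\|\Big)\le\eta. \tag{18}$$
Sums of admissible fields are admissible, by concatenation. Every $\xi\in H_F$ is admissible: take $\tilde z=t\xi/h$ and $\tilde u=u_*+\tilde z$ with $h$ small.

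Now let $a=0$. If all multiples of $\xi$ are admissible, then so is $-P(\xi\cdot\nabla\xi)$. To see this, first move from $u_*$ to $u_*+\Lambda\xi$. Then hold $\tilde z$ constant and follow
$$\tilde u=u_*+\Lambda\xi-\Lambda^2t\,P(\xi\cdot\nabla\xi),\qquad0\le t\le\Lambda^{-2}.$$
Finally move by $-\Lambda\xi$. On the middle piece the integrand of (18) is $O(\Lambda)$, so its integral tends to $0$ as $\Lambda\to\infty$.

Suppose $H_k$ and $H_l$ are admissible. Apply the last fact to $\xi\pm\xi'$, with $\xi\in H_k$ and $\xi'\in H_l$. It shows that all multiples of $P(\xi\cdot\nabla\xi'+\xi'\cdot\nabla\xi)$ are admissible. For $\xi=k^\perp\cos(k\cdot x+\phi)$ and $\xi'=l^\perp\cos(l\cdot x+\phi')$, the curl of this field is
$$(|k|^2-|l|^2)(k^\perp\cdot l)\cos(k\cdot x+\phi)\cos(l\cdot x+\phi').$$
If $k,l$ are non-parallel and $|k|\ne|l|$, these fields span $H_{k+l}+H_{k-l}$. By (F4), every trigonometric polynomial in $H$ is admissible when $a=0$.

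*Step 4: braking.* Let $\eta$ be small, and suppose that $H_k$ is admissible for all $|k|\le R'/\eta$. We claim that
$$B(\varepsilon,R')\leadsto B(\varepsilon+C\eta,1).$$

The ball $\{\|u\|_1\le R'\}$ has a finite $2\eta$-net in $H$ consisting of polynomials $u_*$ with modes $|k|\le R'/\eta$. For each $u_*$, take paths satisfying (18) with $\xi=-u_*$. Extend them as constants to $[0,2\eta]$.

Let $\|u_0-u_*\|\le2\eta$ and $|z-\tilde z|<\eta$. Then (17) with $y=\tilde u-\tilde z$ gives
$$\sup_t\|u-\tilde u\|+\|u-\tilde u\|_{L^2V}\le C\eta .$$
Hence $\int_0^{2\eta}\|u\|\le C\eta$. Comparing with the zero velocity in (7), we get $\|\theta_{2\eta}-\theta_0\|_{-1}\le C\eta$.

On $[\eta,2\eta]$ we have $\tilde u=0$, and $\tilde z$ is constant. So (4), restarted at time $\eta$, gives $\eta\|u_{2\eta}\|_1^2\le C\eta^2$. This proves the claim.

Steps 1–4 prove case (I), with $R_*=1$. For general $a$ they give $N(\varepsilon)$, depending only on $\varepsilon$ and the physical parameters, such that
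$$F\supset\{0<|k|\le N(\varepsilon)\}\quad\Longrightarrow\quad L(R)\leadsto B(\varepsilon,1)\ \text{ for all }R. \tag{19}$$

*Step 5: a fixed set of modes suffices in case (II).* Let $W^0$ be an auxiliary noise with modes $\pm(1,0),\pm(1,1)$ and unit coefficients. We use its sample paths as controls. Let $s_0$ be its exponent in (F1), and let $C_0$ be its constant in (10). Set $R_*=1+2\sqrt{C_0+1}$.

We can choose an integer $T_0$, a number $A^0$ and a compact set $\mathcal K$ of paths of $W^0$ on $[0,T_0]$ with the following property. For all data with $\|u_0\|_1\le R_*$, each of these events for the passive system driven by $W^0$ has probability at least $3/4$:

- $\|\bar u_{T_0}\|_1\le R_*-1$. This follows from (10).
- $\|\bar\theta_{T_0}\|_{-s_0}\le\frac14\|\theta_0\|_{-s_0}$. Use (12) and (F2) on $[0,1]$, and then (F1).
- $A\le A^0$ and $W^0\in\mathcal K$. This follows from (11) and tightness of Wiener measure.

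So for each such state, some path $\bar z\in\mathcal K$ realizes all three events.

Let $r=\frac13e^{-C_*(T_0)A^0}$, and cover $\mathcal K$ by finitely many tubes of radius $r$. If $F$ contains the modes of $W^0$, then Proposition 5 and the tube criterion give, for every $d\le r$,
$$\{\|\theta\|_{-s_0}\le d,\ \|u\|_1\le R_*\}\leadsto\{\|\theta\|_{-s_0}\le d/2,\ \|u\|_1\le R_*\}. \tag{20}$$

The numbers $s_0$ and $r$ depend only on the physical parameters. Choose $\varepsilon_1$ so that $\|\theta\|_{-1}\le\varepsilon_1$ implies $\|\theta\|_{-s_0}\le r$ on $\Theta$. Set $N_0=\max(2,N(\varepsilon_1))$. Then (19), followed by finitely many applications of (20), proves case (II). ∎

## 6. Proof of the Theorem

Existence was shown in Section 2.

**Proof of (a).** By (16), we can fix $\varepsilon$ so that $\mathbb P(\mathfrak n=\infty\mid\mathcal F_\tau)\ge1/2$ whenever $X_\tau\in B:=B(\varepsilon,R_*)$. By Proposition 8, $\{\mathcal E\le R_{\mathcal E}\}\leadsto B$, with some constants $h$ and $\pi_0$.

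We define successive trials. Let $\tau_0$ be the first time at which $\mathcal E\le R_{\mathcal E}$. Given $\tau_j<\infty$, define a stopping time $\chi_j$ as follows.

- If $X_{\tau_j+h}\notin B$, set $\chi_j=\tau_j+h$.
- Otherwise, start the blocks of Section 4 at $\tau_j+h$, and set $\chi_j=\tau_j+h+(\mathfrak n+1)T$. This may be infinite.

Let $\tau_{j+1}$ be the first time $t\ge\chi_j$ at which $\mathcal E_t\le R_{\mathcal E}$. By Lemma 2, it is almost surely finite when $\chi_j$ is. On $\{\tau_j<\infty\}$,
$$\mathbb P(\tau_{j+1}<\infty\mid\mathcal F_{\tau_j})\le1-\pi_0/2 .$$

For small $b>0$, Lemma 2, Cauchy–Schwarz and (16) give
$$\begin{aligned}\mathbb E\big[e^{b(\tau_{j+1}-\tau_j)};\tau_{j+1}<\infty\mid\mathcal F_{\tau_j}\big]&\le\sum_{n\ge0}e^{b(h+nT)}\,\mathbb E\big[(1+\mathcal E_{\tau_j+h+nT})^{1/2};\ \chi_j=\tau_j+h+nT\mid\mathcal F_{\tau_j}\big]\\&\le C\sum_{n\ge0}e^{bnT-q_1n/8}=:C_3<\infty .\end{aligned}$$
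By Hölder's inequality, the same expectation with $\gamma<b$ in place of $b$ is at most
$$C_3^{\gamma/b}(1-\pi_0/2)^{1-\gamma/b}.$$
Fix $\gamma\le1/(4T)$ so small that this is less than $1$. Summing a geometric series, and using Lemma 2 for $\tau_0$, we obtain
$$\sum_j\mathbb E[e^{\gamma\tau_j};\ \tau_j<\infty\mid\mathcal F_0]\le C(1+\|u_0\|^2).$$

So almost surely there is a last finite $\tau_j$. Call it $\tau_*$. It satisfies $\mathbb E[e^{\gamma\tau_*}\mid\mathcal F_0]\le C(1+\|u_0\|^2)$, and its trial has $\mathfrak n=\infty$. By (14) and the boundedness of $\Theta$,
$$\|\theta_t\|_{-s}\le Ce^{-\gamma(t-\tau_*)}\qquad\text{for all }t\ge0 .$$
This is (a), with $K=Ce^{\gamma\tau_*}$.

**Proof of (b).** Start the blocks at $\tau=0$, and take $q=q_1/2$. For $t\in[nT,(n+1)T]$, (14) and (15) give
$$\mathbb E[\|\theta_t\|_{-s}^q;\ \mathfrak n=\infty]\le C_R\|\theta_0\|_{-s}^q\,e^{-qn/2}.$$
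By (16) with exponent $q_1=2q$, and by (a),
$$\mathbb E[\|\theta_t\|_{-s}^q;\ \mathfrak n<\infty]\le\mathbb P(\mathfrak n<\infty)^{1/2}\big(\mathbb E\|\theta_t\|_{-s}^{2q}\big)^{1/2}\le C_R\|\theta_0\|_{-s}^q\,e^{-q\gamma t}.$$
Adding the two bounds proves (b).

**Proof of (c).** By conditioning on $\{\|u_0\|\le R\}$ and letting $R\to\infty$, we may assume that $u_0$ is bounded.

Fix $n\ge1$. For $t>n+1$, Lemma 2 gives a deterministic time $t'\in[t-n-1,t-n]$ with $\mathbb E\|u_{t'}\|_1^2\le C$. Run the passive system from $X_{t'}$ for time $n+1$, with the same noise.

Its variable $A$ is bounded in probability as $t\to\infty$, by (11). Also $\|\theta_{t'}\|_{-s}\to0$, by (a). Proposition 5, with $T=n+1$, therefore shows that $\|u_t-\bar u_t\|\to0$ in probability.

By (F3) and the moment bound at $t'$, the distance from the law of $\bar u_t$ to $\mu$ tends to $0$ as $n\to\infty$, uniformly in $t$. Hence $u_t$ converges in law to $\mu$. Together with (a), this gives convergence to $\delta_0\otimes\mu$.

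Any stationary law must equal this limit. Conversely, $\theta=0$ together with a stationary homogeneous velocity is a stationary solution of (1). ∎
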